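\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Leray}{\mathbb{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ddt}{\frac{\rd}{\rd t}}
\newcommand{\Grad}{\nabla}
\newcommand{\Div}{\nabla \cdot}
\newcommand{\Laplace}{\Delta}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\inner}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{repthm}[1]{\renewcommand{\reptitle}{Theorem \ref{#1}}\begin{repinner}}{\end{repinner}}

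\title[Non-resistive MHD in the energy space]{Local existence in the energy space and a geometric regularity criterion for the non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local existence and uniqueness for the viscous, non-resistive magnetohydrodynamics (MHD) equations on $\T^{n}$, $n=2,3$, and for the associated Stokes model, with a magnetic field that lies in $L^{2}$ and is differentiable only along a smooth family of flux surfaces. The velocity is Lipschitz, and the existence time does not depend on any bound for the field across the surfaces. The theory therefore reaches infinitely thin magnetic layers, where it yields Peskin's immersed boundary problem. In two dimensions we also show that a smooth solution cannot blow up while the direction of the magnetic field satisfies a scale-invariant Lipschitz condition on the set where the field is strong.
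\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the system
\begin{subequations}
\label{eqn:MHD}
\begin{align}
\eps \Big( \frac{\pd u}{\pd t} + (u \cdot \Grad) u \Big) - \Laplace u + \Grad p &= \Div (B \otimes B), \label{eqn:MHD-u} \\
\frac{\pd B}{\pd t} + (u \cdot \Grad) B &= (B \cdot \Grad) u, \label{eqn:MHD-B} \\
\Div u = \Div B &= 0 \label{eqn:MHD-Div}
\end{align}
\end{subequations}
on $\T^{n} = \R^{n}/\mathbb{Z}^{n}$, $n = 2,3$. For $\eps = 1$ these are the viscous, non-resistive MHD equations. For $\eps = 0$ they are the Stokes model of magnetic relaxation, for which no initial velocity is prescribed. We treat the two cases together. The viscosity has been scaled to one, and $u$ and $p$ have zero mean.

Our aim is to show that regularity for \eqref{eqn:MHD} is governed by the energy and the shape of the field lines, rather than by the strength of the field. To describe the shape, call a finite family $\ZZ = (Z_{1}, \dots, Z_{r})$ of smooth vector fields on $\T^{n}$ a \emph{striation} if
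\begin{itemize}
\item[(Z1)] each bracket $[Z_{i}, Z_{j}]$ is a linear combination of the $Z_{l}$ with smooth coefficients;
\item[(Z2)] near each point there are coordinates $(\theta, a) \in \R^{n-1} \times \R$ in which $\pd_{\theta_{1}}, \dots, \pd_{\theta_{n-1}}$ are such combinations.
\end{itemize}
For a word $\alpha = (\alpha_{1}, \dots, \alpha_{k})$ put $Z^{\alpha} = Z_{\alpha_{1}} \cdots Z_{\alpha_{k}}$ and $|\alpha| = k$, and let
\[
\norm{h}_{(k)}^{2} = \sum_{|\alpha| \leq k} \norm{Z^{\alpha} h}_{L^{2}}^{2}, \qquad |h|_{(k)} = \sum_{|\alpha| \leq k} \norm{Z^{\alpha} h}_{L^{\infty}}.
\]
A \emph{striated solution} on $[0,T]$ is a distributional solution of \eqref{eqn:MHD} with $u \in L^{\infty}(0,T; W^{1,\infty})$ such that, writing $X$ for the flow of $u$, $v = u \circ X$ and $q = p \circ X$,
\[
B \circ X = (\Grad X) B_{0}, \qquad |\Grad v|_{(2)} \in L^{2}(0,T), \qquad |q|_{(1)} \in L^{\infty}(0,T).
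\]

\begin{thm}
\label{thm:Existence}
Let $\ZZ$ be a striation. Let $B_{0} = \sum b_{i} Z_{i}$ and $u_{0}$ be divergence-free, with $\norm{b}_{(11)} + \norm{u_{0}}_{H^{8}} \leq M$. Then there is a time $T_{*} = T_{*}(\ZZ, M) > 0$ such that \eqref{eqn:MHD} has exactly one striated solution on $[0,T_{*}]$. It satisfies $B \in C([0,T_{*}]; L^{2})$ and the energy equality, and it is smooth if the data are smooth.
\end{thm}

Here is the main example. Let $\psi$ be a smooth function and $Y$ a smooth divergence-free field with $Y \cdot \Grad \psi = 0$. In 2D one may take $Y = \Grad^{\perp} \psi$; in 3D the level sets of $\psi$ are flux surfaces. Let $I$ be a compact interval of regular values of $\psi$, and let $\chi$ be a smooth function equal to $0$ near $I$ and to $1$ near the critical values. The smooth linear combinations of the fields $(\pd_{i} \psi) \pd_{j} - (\pd_{j} \psi) \pd_{i}$ and $\chi(\psi) \pd_{i}$ are exactly the smooth fields $Z$ with $Z\psi \in \chi(\psi) C^{\infty}$, so these fields form a striation. Theorem~\ref{thm:Existence} then applies to
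\begin{equation}
\label{eqn:Example}
B_{0} = \beta(\psi) Y \quad \text{for every } \beta \in L^{2}(\R) \text{ supported in } I,
\end{equation}
and $T_{*}$ depends on $\beta$ only through $\norm{\beta}_{L^{2}}$. The field may be unbounded on every open subset of $\psi^{-1}(I)$.

Local existence for \eqref{eqn:MHD} in $H^{s}(\R^{n})$, $s > n/2$, is due to \cite{FMRR14}. The hypotheses were weakened by \cite{CMRR16}, \cite{FMRR17} and \cite{LTY17}, but in each of these results the magnetic field is continuous. On the usual scales of spaces one can go no further: \cite{CNY24} proved ill-posedness for $(u_{0}, B_{0}) \in H^{n/2-1} \times H^{n/2}$, and \cite{BGG26} proved norm inflation for $B$ in $\dot{B}^{0}_{\infty,1}$. On the other hand, the relaxation process of \cite{Moffatt85}, which motivates much of this work, is expected to produce tangential discontinuities, and the energy identity controls $B$ only in $L^{2}$.

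Regularity along a family of vector fields was used by \cite{Chemin93} for vortex patches, and later by \cite{Hmidi14} for ideal MHD and by \cite{LiaoZhang19} for density patches. In those problems the rough quantity is bounded. In ours the stress $B \otimes B$ is only integrable, and we may even let it concentrate on a hypersurface.

\begin{thm}
\label{thm:Sheets}
Let $B_{0}^{j} = \sum b_{i}^{j} Z_{i}$ satisfy the hypotheses of Theorem~\ref{thm:Existence} with the same $\ZZ$, $M$ and $u_{0}$, and suppose that $b_{i}^{j} b_{l}^{j} \rightharpoonup \mu_{il}$ as measures. Then $u^{j} \to u$ in $L^{2}(0,T_{*}; C^{0})$, where $u \in L^{\infty}(0,T_{*}; W^{1,\infty})$ depends only on $u_{0}$ and $\mu$. If $X$ is the flow of $u$, then $u$ solves \eqref{eqn:MHD-u} with $B \otimes B$ replaced by the push-forward under $X$ of the measure $\sum_{i,l} (Z_{i} X \otimes Z_{l} X) \mu_{il}$.
\end{thm}

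For instance, take $n = 2$, $Y = \Grad^{\perp} \psi$ and $(\beta^{j})^{2} \rightharpoonup \delta_{0}$ in \eqref{eqn:Example}, and suppose that $\{ \psi = 0 \}$ is a single closed orbit $\gamma$ of $Y$. With $\Gamma(\theta, t) = X(\gamma(\theta), t)$, the limiting force is
\[
\int \pd_{\theta}^{2} \Gamma \, \delta(x - \Gamma(\theta,t)) \, \rd \theta.
\]
This is Peskin's problem of an elastic string immersed in a fluid. It was solved by \cite{LinTong19} and \cite{MRS19} for $\eps = 0$, and by \cite{TongWei25} for $\eps = 1$; \cite{Tong21} obtained it as the limit of a different regularisation. Theorem~\ref{thm:Sheets} derives it from MHD, and allows any finite measure's worth of strings at once.

The second part of the paper concerns the breakdown of smooth solutions in 2D. The known continuation criteria ask for a bound on the size of $B$, $\Grad u$ or their derivatives; see \cite{CheminMasmoudi01}, \cite{JiuNiu06}, \cite{FanOzawa09} and \cite{ZhouFan11}. The following one involves only the direction of $B$.

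\begin{thm}
\label{thm:Direction}
Let $n = 2$ and let $(u,B)$ be a smooth solution of \eqref{eqn:MHD} on $[0,T)$, $T < \infty$. If, for some $\Lambda > 0$,
\begin{equation}
\label{eqn:Direction}
\int_{0}^{T} \Big\| \Grad \frac{B}{|B|} \Big\|_{L^{\infty}(\{ |B(t)| > \Lambda \})}^{2} \, \rd t < \infty,
\end{equation}
then the solution extends smoothly beyond time $T$.
\end{thm}

The integral in \eqref{eqn:Direction} is invariant under the natural scaling of \eqref{eqn:MHD}. The theorem is an analogue of the vorticity direction criterion of \cite{ConstantinFefferman93}. A criterion on the direction of $B$ was given by \cite{TYZ13}, but for an inviscid system with magnetic hyperdiffusion. We do not decide whether smooth solutions are global, which remains the main open problem for \eqref{eqn:MHD}.

The main obstacle to Theorem~\ref{thm:Existence} is that $\Grad u$ is, roughly, a singular integral of $B \otimes B$. Any argument that treats the Lorentz force as a perturbation is therefore confined to times of order $\norm{B_{0}}_{L^{\infty}}^{-2}$. In Lagrangian coordinates, however, the force is $-V^{*} V X$, where $V = B_{0} \cdot \Grad$ and $V^{*}$ is its adjoint in $L^{2}$. This structure is familiar from the stability theory of a uniform field (see \citealp{LXZ15}). We show that its sign survives tangential differentiation, with errors that the viscosity controls even when $B_{0}$ is unbounded.

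\begin{thm}
\label{thm:Commutator}
Let $V = \sum b_{i} Z_{i}$ with $\norm{b}_{(11)} \leq M$. There is a constant $C = C(\ZZ)$ such that, for $0 \leq k \leq 8$,
\[
\sum_{|\alpha| \leq k} \inner{Z^{\alpha} V^{*} V h}{Z^{\alpha} h} \geq \tfrac{1}{2} \norm{V h}_{(k)}^{2} - C M^{2} \norm{\Grad h}_{(k)}^{2}.
\]
\end{thm}

A second obstacle is that the usual energy estimate requires one more derivative of the pressure than we can control. At top order we therefore test the equation with the displacement instead of the velocity. The constraint $\det \Grad X = 1$ then removes the worst pressure term.

The paper is organised as follows. Section~\ref{sec:Commutator} proves Theorem~\ref{thm:Commutator}, and Section~\ref{sec:Stokes} gives a Lipschitz estimate for the steady Stokes system. Theorems~\ref{thm:Existence} and~\ref{thm:Sheets} are proved in Section~\ref{sec:Existence}, and Theorem~\ref{thm:Direction} in Section~\ref{sec:Direction}. An interpolation inequality is left to Appendix~\ref{app:Interpolation}. We have not tried to minimise the number of tangential derivatives.

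\section{Commutator estimates}
\label{sec:Commutator}

In this section and the next, $C$ depends only on $\ZZ$. We use the conventions $(\Grad h)_{ik} = \pd_{k} h_{i}$ and $(\Div P)_{i} = \sum_{k} \pd_{k} P_{ik}$, and we set
\[
\norm{h}_{(k,-1)} = \sum_{|\alpha| \leq k} \norm{Z^{\alpha} h}_{H^{-1}}, \qquad \norm{\varphi}_{*} = \norm{\varphi}_{L^{2}}^{1/2} \norm{\varphi}_{H^{1}}^{1/2}.
\]
The iterated commutators of a standard mollifier with smooth vector fields are uniformly bounded on $L^{2}$ (Friedrichs' lemma). Mollification is thus uniformly bounded in each norm $\norm{\cdot}_{(k)}$, and it suffices to prove the estimates below for smooth functions.

We first collect some calculus. The commutator $[Z^{\alpha}, \pd_{j}]$ is a finite sum of terms $c \, \pd_{l} Z^{\beta}$, and also a finite sum of terms $c \, Z^{\beta} \pd_{l}$, with $c$ smooth and $|\beta| < |\alpha|$. Hence $\norm{\Div P}_{(k,-1)} \leq C \norm{P}_{(k)}$ and, if $h$ has zero mean,
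\begin{equation}
\label{eqn:Poincare}
\norm{h}_{(k+1)} + \sum_{|\alpha| \leq k} \norm{Z^{\alpha} h}_{H^{1}} \leq C \norm{\Grad h}_{(k)}, \qquad \norm{h}_{(k)} \leq C \norm{\Grad h}_{(k,-1)}.
\end{equation}
The last bound follows by induction on $k$ from $\norm{g}_{L^{2}} \leq C \norm{\Grad g}_{H^{-1}} + |\int g|$. Next, for $|\alpha| = k \geq 1$,
\begin{equation}
\label{eqn:Parts}
\big| \inner{Z^{\alpha} \Div P}{Z^{\alpha} h} + \inner{Z^{\alpha} P}{Z^{\alpha} \Grad h} \big| \leq C \norm{P}_{(k-1)} \norm{\Grad h}_{(k)}.
\end{equation}
To see this, commute the divergence outwards and integrate by parts; in those error terms that still carry $k$ derivatives of $P$, move one $Z_{i}$ to the other factor. For $k = 0$ the left-hand side vanishes.

Finally, the usual proofs by integration by parts give the interpolation and Moser inequalities
\begin{gather}
\norm{h}_{(k-1)} \leq \eta \norm{h}_{(k)} + C_{\eta} \norm{h}_{L^{2}} \qquad (\eta > 0), \label{eqn:Interp} \\
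\norm{Z^{\alpha} g \, Z^{\beta} h}_{L^{2}} \leq C \big( \norm{g}_{L^{\infty}} \norm{h}_{(k)} + \norm{g}_{(k)} \norm{h}_{L^{\infty}} \big) \qquad (|\alpha| + |\beta| \leq k); \label{eqn:Moser}
\end{gather}
compare \cite{Gues90} and \cite{MasmoudiRousset12}.

Now cover $\T^{n}$ by finitely many coordinate cubes $Q$, each compactly contained in a chart as in (Z2), and put
\[
\norm{h}_{\XX^{p}} = \max_{Q} \norm{h}_{L^{p}_{a} L^{\infty}_{\theta}(Q)}.
\]

\begin{lemma}
\label{lem:Aniso}
We have $\norm{g}_{\XX^{2}} \leq C \norm{g}_{(2)}$, and
\begin{align}
\norm{g \varphi}_{L^{2}} &\leq C \norm{g}_{(2)} \norm{\varphi}_{*}, \label{eqn:Trace} \\
\norm{h}_{L^{\infty}(Q)} &\leq C \norm{(h, \pd_{a} h)}_{L^{1}_{a} L^{\infty}_{\theta}(Q)}. \label{eqn:Sup}
\end{align}
In particular $|h|_{(k)} \leq C \norm{\Grad h}_{(k+2)}$ if $h$ has zero mean.
\end{lemma}

\begin{proof}
The first bound is Sobolev's inequality in the $n - 1 \leq 2$ variables $\theta$. The fundamental theorem of calculus in $a$ gives \eqref{eqn:Sup}. It also gives $\norm{\varphi}_{L^{\infty}_{a} L^{2}_{\theta}(Q)} \leq C \norm{\varphi}_{*}$, and \eqref{eqn:Trace} follows by H\"older's inequality. The last claim follows from \eqref{eqn:Sup} and \eqref{eqn:Poincare}.
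\end{proof}

\begin{repthm}{thm:Commutator}
Let $V = \sum b_{i} Z_{i}$ with $\norm{b}_{(11)} \leq M$. Then, for $0 \leq k \leq 8$,
\[
\sum_{|\alpha| \leq k} \inner{Z^{\alpha} V^{*} V h}{Z^{\alpha} h} \geq \tfrac{1}{2} \norm{V h}_{(k)}^{2} - C M^{2} \norm{\Grad h}_{(k)}^{2}.
\]
\end{repthm}

\begin{proof}
We do not assume that $V$ is divergence-free, so that
\[
V^{*} = -V - \sum_{i} (Z_{i} b_{i} + b_{i} \Div Z_{i}).
\]
Call $g$ a \emph{coefficient} if $\norm{g}_{(2)} \leq CM$. Let $1 \leq |\alpha| \leq k$. By (Z1) and Leibniz's rule, $[Z^{\alpha}, V]$ and $[Z^{\alpha}, V^{*}]$ are finite sums of operators $g Z^{\gamma}$, where $g$ is a coefficient and $|\gamma| \leq k$. In the first of these sums $|\gamma| \geq 1$. By \eqref{eqn:Trace},
\[
\norm{[Z^{\alpha}, V] h}_{L^{2}} \leq CM \norm{\Grad h}_{(k)}.
\]
Placing the coefficient on the second factor, we get in the same way
\[
|\inner{[Z^{\alpha}, V^{*}] V h}{Z^{\alpha} h}| \leq CM \norm{V h}_{(k)} \norm{\Grad h}_{(k)}.
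\]
Since
\[
\inner{Z^{\alpha} V^{*} V h}{Z^{\alpha} h} = \norm{Z^{\alpha} V h}_{L^{2}}^{2} - \inner{Z^{\alpha} V h}{[Z^{\alpha}, V] h} + \inner{[Z^{\alpha}, V^{*}] V h}{Z^{\alpha} h},
\]
and both commutators vanish when $|\alpha| = 0$, Young's inequality completes the proof.
\end{proof}

The same expansions and Lemma~\ref{lem:Aniso} give three further bounds:
\begin{align}
\norm{V h}_{(7)} &\leq CM \norm{\Grad h}_{(8)}, \label{eqn:V1} \\
|\inner{Z^{\alpha} V^{*} h}{\varphi}| &\leq CM \norm{h}_{(|\alpha|+1)} \norm{\varphi}_{*} && (|\alpha| \leq 8), \label{eqn:V2} \\
\norm{Z^{\alpha} V^{*} V h}_{\XX^{1}} &\leq CM^{2} \max_{i} |Z_{i} h|_{(3)} && (|\alpha| \leq 2). \label{eqn:V3}
\end{align}
In the last one we have used that a product of two coefficients is bounded in $\XX^{1}$.

\section{The Stokes system in Lagrangian coordinates}
\label{sec:Stokes}

Let $X = \mathrm{id} + \xi$ be a volume-preserving bi-Lipschitz map of $\T^{n}$. Put
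\[
A = (\Grad X)^{-1}, \qquad P(v,q) = (\Grad v) A A^{T} - q A^{T}.
\]
If $v = u \circ X$ and $q = p \circ X$, then $(\Laplace u - \Grad p) \circ X = \Div P(v,q)$ and $(\Div u) \circ X = A^{T} : \Grad v$. Composition with $X$ is an isomorphism of $L^{2}$, $H^{1}$ and $H^{-1}$. The basic estimate for the Stokes system therefore gives, for $v$ and $q$ of zero mean,
\begin{equation}
\label{eqn:Stokes0}
\norm{\Grad v}_{L^{2}} + \norm{q}_{L^{2}} \leq C \big( \norm{\Div P(v,q)}_{H^{-1}} + \norm{A^{T} : \Grad v}_{L^{2}} \big),
\end{equation}
with a constant depending on the Lipschitz norm of $X$.

For the rest of this section $X$, $v$ and $q$ are smooth, $v$ and $q$ have zero mean, $A^{T} : \Grad v = 0$, and
\begin{equation}
\label{eqn:Small}
\norm{\Grad \xi}_{(8)} + |\Grad \xi|_{(2)} \leq \delta
\end{equation}
for a small $\delta$. Write $P = P(v,q) = \Grad v - qI + G$ and $L = \norm{\Grad v}_{L^{\infty}} + \norm{q}_{L^{\infty}}$. The matrix $A - I$ is a polynomial in $\Grad \xi$ without constant term. So, by \eqref{eqn:Moser}, for $k \leq 7$,
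\begin{align}
\norm{G}_{(k)} + \norm{\Div v}_{(k)} &\leq C \delta \big( \norm{\Grad v}_{(k)} + \norm{q}_{(k)} + L \big), \label{eqn:G1} \\
|G|_{(2)} + |\Div v|_{(2)} &\leq C \delta \big( |\Grad v|_{(2)} + |q|_{(2)} \big). \label{eqn:G2}
\end{align}

\begin{lemma}
\label{lem:Coercive}
Let $k \leq 7$ and $\eta > 0$. If $\delta$ is small enough, depending on $\eta$, then
\[
- \sum_{|\alpha| \leq k} \inner{Z^{\alpha} \Div P}{Z^{\alpha} v} \geq \tfrac{1}{2} \norm{\Grad v}_{(k)}^{2} - \eta \big( \norm{q}_{(k)} + L \big)^{2} - C_{\eta} \big( \norm{\Grad v}_{L^{2}} + \norm{q}_{L^{2}} \big)^{2}.
\]
\end{lemma}

\begin{proof}
We use \eqref{eqn:Parts}, and estimate the factor $\norm{P}_{(k-1)}$ in the error by \eqref{eqn:Interp}. The main term is
\[
\inner{Z^{\alpha} P}{Z^{\alpha} \Grad v} = \norm{Z^{\alpha} \Grad v}_{L^{2}}^{2} - \inner{Z^{\alpha} q}{Z^{\alpha} \Div v} + \inner{Z^{\alpha} G}{Z^{\alpha} \Grad v}.
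\]
The claim now follows from \eqref{eqn:G1} and Young's inequality.
\end{proof}

The next estimate gives a Lipschitz velocity from a force that is only integrable in the transverse variable.

\begin{prop}
\label{prop:Stokes}
There is $\delta_{0} > 0$ such that, if $\delta \leq \delta_{0}$ and $-\Div P = f$, then
\begin{align}
\norm{\Grad v}_{(k)} + \norm{q}_{(k)} &\leq C \big( \norm{f}_{(k,-1)} + L \big) \qquad (k \leq 7), \label{eqn:StokesL2} \\
|\Grad v|_{(2)} + |q|_{(2)} &\leq C \Big( \norm{f}_{(5,-1)} + \sum_{|\alpha| \leq 2} \norm{Z^{\alpha} f}_{\XX^{1}} \Big). \label{eqn:StokesSup}
\end{align}
\end{prop}

\begin{proof}
Since $\Grad q = f + \Div (\Grad v + G)$, \eqref{eqn:Poincare} and \eqref{eqn:G1} give
\[
\norm{q}_{(k)} \leq C \big( \norm{f}_{(k,-1)} + \norm{\Grad v}_{(k)} + \delta L \big).
\]
Combining this with Lemma~\ref{lem:Coercive} and \eqref{eqn:Stokes0}, we obtain for small $\eta$
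\begin{equation}
\label{eqn:StokesEta}
\norm{\Grad v}_{(k)} + \norm{q}_{(k)} \leq C_{\eta} \norm{f}_{(k,-1)} + C (\eta^{1/2} + \delta) L.
\end{equation}
This contains \eqref{eqn:StokesL2}.

For \eqref{eqn:StokesSup} we work in one cube $Q$. Let $N = \Grad a$, so that $\Grad = N \pd_{a} + \sum_{j} (\Grad \theta_{j}) \pd_{\theta_{j}}$. The traction $\tau = PN$ satisfies
\[
\pd_{a} \tau = -f - \sum_{j} (\pd_{\theta_{j}} P) \Grad \theta_{j} + P \pd_{a} N.
\]
For $|\alpha| \leq 2$, the function $\pd_{a} Z^{\alpha} \tau$ is a sum of terms $c Z^{\beta} \pd_{a} \tau$ and $c Z^{\beta} \pd_{\theta_{j}} \tau$ with $|\beta| \leq 2$. By (Z2) and Lemma~\ref{lem:Aniso}, on $Q$,
\[
|\tau|_{(2)} \leq C \sum_{|\beta| \leq 2} \norm{Z^{\beta} f}_{\XX^{1}} + C \norm{P}_{(5)}.
\]
Write $\Grad v = \pd_{a} v \otimes N + \Grad' v$, where $\Grad' v = \sum_{j} \pd_{\theta_{j}} v \otimes \Grad \theta_{j}$. Then
\[
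|N|^{2} \pd_{a} v - q N = \tau - (G + \Grad' v) N, \qquad N \cdot \pd_{a} v = \Div v - \tr \Grad' v.
\]
This is an invertible linear system for $(\pd_{a} v, q)$ with smooth coefficients. Also $|\Grad' v|_{(2)} \leq C |v|_{(3)} \leq C \norm{\Grad v}_{(5)}$. Taking the maximum over the cubes, and absorbing the small terms by \eqref{eqn:G1} and \eqref{eqn:G2}, we find that
\[
|\Grad v|_{(2)} + |q|_{(2)} \leq C \sum_{|\beta| \leq 2} \norm{Z^{\beta} f}_{\XX^{1}} + C \big( \norm{\Grad v}_{(5)} + \norm{q}_{(5)} \big).
\]
The left-hand side is at least $L$. So \eqref{eqn:StokesSup} follows from \eqref{eqn:StokesEta} on choosing first $\eta$ and then $\delta_{0}$ small.
\end{proof}

\section{Local existence in the energy space}
\label{sec:Existence}

We now prove Theorems~\ref{thm:Existence} and~\ref{thm:Sheets}. The plan is to bound smooth solutions in terms of $M$ alone, then to estimate the difference of two solutions, and finally to pass to the limit.

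To be able to mollify the $b_{i}$, we drop the condition $\Div B = 0$ for the time being. The usual Moser estimates do not need it, and give, for integers $k \geq 3$,
\begin{equation}
\label{eqn:Hk}
\begin{split}
&\ddt \big( \eps \norm{u}_{H^{k}}^{2} + \norm{B}_{H^{k}}^{2} \big) + \norm{\Grad u}_{H^{k}}^{2} \\
&\qquad \leq C_{k} \big( \norm{\Grad u}_{L^{\infty}} + \norm{B}_{L^{\infty}}^{2} \big) \big( \eps \norm{u}_{H^{k}}^{2} + \norm{B}_{H^{k}}^{2} \big).
\end{split}
\end{equation}
By Fourier truncation, as in \cite{FMRR14}, smooth data thus have a local smooth solution. Since $B \circ X = (\Grad X) B_{0}$, it persists as long as $\int \norm{\Grad u}_{L^{\infty}} \, \rd t$ is finite.

Let $V = \sum b_{i} Z_{i}$, so that $B \circ X = VX = B_{0} + V\xi$. Testing \eqref{eqn:MHD-u} and changing variables shows that it is equivalent to
\begin{equation}
\label{eqn:Lagrange}
\eps \pd_{t} v = \Div P(v,q) + f, \qquad f = -V^{*} V X, \qquad \pd_{t} \xi = v.
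\end{equation}
Here $A^{T} : \Grad v = 0$, and $\xi$, $v$ and $q$ have zero mean. Put $F = \Div (B \otimes B)$, so that $f = F \circ X$. As $\pd_{t} u$ is divergence-free, $p$ is also the pressure in the steady problem
\begin{equation}
\label{eqn:Bar}
-\Laplace \bar{u} + \Grad p = F - \eps (u \cdot \Grad) u, \qquad \Div \bar{u} = 0.
\end{equation}
In terms of $\bar{v} = \bar{u} \circ X$, this reads $-\Div P(\bar{v}, q) = f - \eps \Div (v \otimes Av)$. From now on $C$ may depend on $M$.

\begin{prop}
\label{prop:Uniform}
Let $b$ and $u_{0}$ be smooth, with $\norm{b}_{(11)} + \norm{u_{0}}_{H^{8}} \leq M$. The smooth solution exists up to a time $T_{*} = T_{*}(\ZZ, M) > 0$, and
\begin{equation}
\label{eqn:Uniform}
\sup_{[0,T_{*}]} \big( |\Grad X|_{(2)} + \norm{\Grad u}_{L^{\infty}} + \norm{\Grad \bar{u}}_{L^{\infty}} + |q|_{(1)} \big) + \int_{0}^{T_{*}} |\Grad v|_{(2)}^{2} \, \rd t \leq C.
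\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{eqn:Small} holds on $[0,T]$, where $T \leq 1$ and $\delta \leq \delta_{0}$ will be chosen below. The constants $C$ will not depend on $\delta$ or $T$. Put
\[
W = \norm{V \xi}_{(8)}, \qquad \tilde{v} = v - u_{0}.
\]

\emph{Step 1: the steady part.} By \eqref{eqn:V1}--\eqref{eqn:V3} and Lemma~\ref{lem:Aniso},
\begin{equation}
\label{eqn:Force}
\norm{f}_{(6,-1)} + \sum_{|\alpha| \leq 2} \norm{Z^{\alpha} f}_{\XX^{1}} \leq C, \qquad \sum_{|\alpha| \leq 7} |\inner{Z^{\alpha} f}{\varphi}| \leq C (1 + W) \norm{\varphi}_{*}.
\end{equation}
Let $(u^{S}, p^{S})$ solve the steady Stokes system with force $F$, and let $(v^{S}, q^{S})$ be its composition with $X$. Proposition~\ref{prop:Stokes} gives
\begin{equation}
\label{eqn:Steady}
|\Grad v^{S}|_{(2)} + |q^{S}|_{(2)} + \norm{\Grad v^{S}}_{(6)} \leq C, \qquad \norm{\Grad v^{S}}_{(7)} + \norm{q^{S}}_{(7)} \leq C (1 + W).
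\end{equation}
If $\eps = 0$ then $u = \bar{u} = u^{S}$ and $p = p^{S}$, and we go directly to Step~4. In Steps~2 and~3 we take $\eps = 1$.

\emph{Step 2: the Lipschitz bound.} Let $U(t) = \sup_{[0,t]} \norm{\Grad u}_{L^{\infty}}$. Differentiating the identity $\int F \cdot \phi = \int f \cdot (\phi \circ X)$ in time, and using $\pd_{t} f = -V^{*} V v$, we find that
\[
\pd_{t} F = \Div H, \qquad H = ((B \cdot \Grad) u) \otimes B - F \otimes u.
\]
Both $f$ and $|B_{0}|^{2}$ are bounded in $\XX^{1}$, and $X$ is bi-Lipschitz. So the integral of $|H|$ over any ball of radius $\rho$ is at most $C U \rho^{n-1}$. It follows that
\[
\norm{\ee^{h \Laplace} H}_{L^{\infty}} \leq C U h^{-1/2} \qquad (0 < h \leq 1).
\]
Let $\Leray$ be the Leray projector. Since $\Leray F = -\Laplace u^{S}$, Duhamel's formula shows that $w = u - u^{S}$ is given by
\[
w(t) = \ee^{t \Laplace} \big( u_{0} - u^{S}(t) \big) - \int_{0}^{t} \ee^{(t-s) \Laplace} \Leray \Big( (u \cdot \Grad) u(s) + \Div \int_{s}^{t} H(s') \, \rd s' \Big) \, \rd s.
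\]
For $j \geq 1$ and $0 \leq \gamma < 1$, the operator $\Grad^{j} \ee^{h \Laplace} \Leray$ maps $L^{\infty}$ to $C^{\gamma}$ with norm $O(h^{-(j + \gamma)/2})$. Hence
\[
\norm{\Grad w(t)}_{C^{\gamma}} \leq C t^{-\gamma/2} + C t^{(1 - \gamma)/2} (U + U^{2}).
\]
Taking $\gamma = 0$, a continuity argument gives $U \leq C$ if $T$ is small. Next take $\gamma = 4/5$ and apply Lemma~\ref{lem:Interpolation} to $(\Grad w) \circ X = (\Grad v - \Grad v^{S}) A$. With \eqref{eqn:Steady} this gives
\begin{equation}
\label{eqn:Lip}
\norm{\Grad v}_{L^{\infty}} \leq C, \qquad |\Grad v|_{(2)} \leq C \big( t^{-2/5} + \norm{\Grad v}_{(6)} \big).
\end{equation}

The pair $(\bar{u} - u^{S}, p - p^{S})$ solves the steady Stokes system with a bounded force, and $-\Laplace (p - p^{S}) = \tr (\Grad u)^{2}$ is bounded. Both members of the pair are therefore Lipschitz. Applying \eqref{eqn:StokesL2} to $(\bar{v}, q)$, we conclude that
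\begin{equation}
\label{eqn:Pressure}
\norm{\Grad \bar{u}}_{L^{\infty}} + |q|_{(1)} \leq C, \qquad \norm{q}_{(7)} \leq C \big( 1 + W + \norm{\tilde{v}}_{(7)} \big).
\end{equation}

\emph{Step 3: the velocity, with seven derivatives.} Apply $Z^{\alpha}$ to \eqref{eqn:Lagrange}, pair with $Z^{\alpha} \tilde{v}$ and sum over $|\alpha| \leq 7$. The pairing of $Z^{\alpha} \Div P$ with $Z^{\alpha} v$ is estimated by Lemma~\ref{lem:Coercive}. Its pairing with $Z^{\alpha} u_{0}$ is at most $C \norm{P}_{(7)}$. By \eqref{eqn:Force}, the force contributes at most
\[
C (1 + W) \norm{\tilde{v}}_{(7)}^{1/2} \norm{\Grad \tilde{v}}_{(7)}^{1/2}.
\]
Let $\eta > 0$. If $\delta$ is small enough, depending on $\eta$ and $M$, then \eqref{eqn:Pressure} and Young's inequality yield
\[
\ddt \norm{\tilde{v}}_{(7)}^{2} + \tfrac{1}{2} \norm{\Grad v}_{(7)}^{2} \leq \eta W^{2} + C_{\eta} \big( 1 + \norm{\tilde{v}}_{(7)}^{2} \big).
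\]
As $\tilde{v}(0) = 0$, for $t \leq T \leq 1/C_{\eta}$ we get
\begin{equation}
\label{eqn:Velocity}
\sup_{[0,t]} \norm{\tilde{v}}_{(7)}^{2} + \int_{0}^{t} \norm{\Grad v}_{(7)}^{2} \leq C \eta \int_{0}^{t} W^{2} + C C_{\eta} t.
\end{equation}

\emph{Step 4: the displacement, with eight derivatives.} Apply $Z^{\alpha}$ to \eqref{eqn:Lagrange}, with $|\alpha| \leq 8$, and pair with $Z^{\alpha} \xi$. Put $R = 1 + \norm{\Grad v}_{(7)} + \norm{q}_{(7)}$. By \eqref{eqn:Parts}, \eqref{eqn:Moser} and \eqref{eqn:Small},
\begin{align*}
-\inner{Z^{\alpha} \Div P}{Z^{\alpha} \xi} &= \inner{(Z^{\alpha} \Grad v) A A^{T} - (Z^{\alpha} q) A^{T}}{Z^{\alpha} \Grad \xi} + O(R) \\
&= \frac{1}{2} \ddt \norm{(Z^{\alpha} \Grad \xi) A}_{L^{2}}^{2} - \inner{Z^{\alpha} q}{A^{T} : Z^{\alpha} \Grad \xi} + O(R).
\end{align*}
We claim that the pressure term is also $O(R)$. This is clear if $|\alpha| = 0$. Otherwise write $Z^{\alpha} = Z^{\alpha'} Z_{i}$. Jacobi's formula gives
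\begin{equation}
\label{eqn:Jacobi}
A^{T} : Z_{i} \Grad \xi = Z_{i} \log \det \Grad X = 0.
\end{equation}
Applying $Z^{\alpha'}$, we see that $-A^{T} : Z^{\alpha} \Grad \xi$ is a sum of terms $Z^{\beta} Z_{j} A^{T} : Z^{\gamma} Z_{i} \Grad \xi$ with $|\beta| + |\gamma| \leq 6$. So $\norm{A^{T} : Z^{\alpha} \Grad \xi}_{(1)} \leq C$ by \eqref{eqn:Moser}, and the claim follows on moving one derivative off $q$.

For the force, write $f = -V^{*} V \xi - V^{*} B_{0}$. By Theorem~\ref{thm:Commutator} and \eqref{eqn:V2},
\[
-\sum_{|\alpha| \leq 8} \inner{Z^{\alpha} f}{Z^{\alpha} \xi} \geq \tfrac{1}{2} W^{2} - C.
\]
For the inertial term, write
\[
\inner{Z^{\alpha} \pd_{t} v}{Z^{\alpha} \xi} = \ddt \inner{Z^{\alpha} \tilde{v}}{Z^{\alpha} \xi} - \inner{Z^{\alpha} \tilde{v}}{Z^{\alpha} v}.
\]
By \eqref{eqn:Poincare} and one integration by parts,
\[
|\inner{Z^{\alpha} \tilde{v}}{Z^{\alpha} \xi}| \leq C \norm{\tilde{v}}_{(7)} \norm{\Grad \xi}_{(8)}, \qquad |\inner{Z^{\alpha} \tilde{v}}{Z^{\alpha} v}| \leq C \big( 1 + \norm{\Grad v}_{(7)}^{2} \big).
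\]
We sum over $\alpha$ and integrate in time, bounding $R$ by \eqref{eqn:Steady} if $\eps = 0$ and by \eqref{eqn:Pressure} if $\eps = 1$. Young's inequality leaves
\begin{equation}
\label{eqn:Displacement}
\norm{\Grad \xi(t)}_{(8)}^{2} + \int_{0}^{t} W^{2} \leq Ct + C \eps \Big( \sup_{[0,t]} \norm{\tilde{v}}_{(7)}^{2} + \int_{0}^{t} \norm{\Grad v}_{(7)}^{2} \Big).
\end{equation}

\emph{Step 5: conclusion.} If $\eps = 1$, insert \eqref{eqn:Velocity} into \eqref{eqn:Displacement}, and fix $\eta$ so small that the term in $W$ is absorbed. This fixes $\delta$. If $\eps = 0$, take $\delta = \delta_{0}$. In both cases $\norm{\Grad \xi(t)}_{(8)}^{2} + \int_{0}^{t} W^{2} \leq Ct$. By \eqref{eqn:Steady}, or by \eqref{eqn:Lip} and \eqref{eqn:Velocity}, we also have $\int_{0}^{T} |\Grad v|_{(2)}^{2} \leq C$. Therefore
\[
\norm{\Grad \xi(t)}_{(8)} + |\Grad \xi(t)|_{(2)} \leq C t^{1/2},
\]
which is at most $\delta/2$ for $t \leq T_{*}(\ZZ, M)$. By continuity, \eqref{eqn:Small} and all the bounds above hold for as long as the solution exists in $[0,T_{*}]$. They include a bound on $\norm{\Grad u}_{L^{\infty}}$, so the solution exists on the whole interval.
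\end{proof}

The estimate for differences follows the same pattern, with seven fewer derivatives.

\begin{prop}
\label{prop:Difference}
Let $X$ and $X'$ be the flows of two striated solutions on $[0,T_{*}]$ with the same $u_{0}$, and with $\norm{b}_{(11)}, \norm{b'}_{(11)} \leq M$. Suppose that the second solution satisfies \eqref{eqn:Uniform}. Put $\zeta = X - X'$ and $E = (V'^{*} V' - V^{*} V) X'$. Then
\[
\sup_{[0,T_{*}]} \norm{\Grad \zeta}_{(1)}^{2} + \int_{0}^{T_{*}} \norm{\Grad \pd_{t} \zeta}_{L^{2}}^{2} \, \rd t \leq C \int_{0}^{T_{*}} \norm{E}_{(1,-1)}^{2} \, \rd t,
\]
where $C$ depends also on $\sup_{t} ( |\Grad X|_{(2)} + \norm{\Grad v}_{L^{\infty}} )$.
\end{prop}

\begin{proof}
Let $z = v - v'$ and $\pi = q - q'$, and put
\[
W = \norm{V \zeta}_{(1)}, \qquad Y = \norm{\Grad \zeta}_{(1)} + \eps \norm{z}_{L^{2}} + \norm{E}_{(1,-1)}, \qquad \lambda = 1 + |\Grad v'|_{(1)}.
\]
With $P$ and $P'$ denoting the stresses associated with $X$ and $X'$, we have
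\begin{equation}
\label{eqn:Difference}
\eps \pd_{t} z = \Div \big( P(z, \pi) + G' \big) - V^{*} V \zeta + E, \qquad A^{T} : \Grad z = (A' - A)^{T} : \Grad v',
\end{equation}
where $G' = (P - P')(v', q')$. Note that $\norm{G'}_{L^{2}} \leq CY$ and $\norm{G'}_{(1)} \leq C \lambda Y$. For $|\alpha| \leq 1$, applying $Z^{\alpha}$ to any term of the first equation gives an element of $L^{2}(0,T_{*}; H^{-1})$. Moreover $Z^{\alpha} z \in L^{2}(0,T_{*}; W^{1,\infty})$. This justifies the pairings below.

Subtract the Lagrangian forms of \eqref{eqn:Bar} for the two solutions in the same way. As $\Grad \bar{v}'$ and $q'$ are bounded, \eqref{eqn:Stokes0} and \eqref{eqn:V2} give
\[
\norm{\pi}_{L^{2}} \leq C (W + Y).
\]
Pairing \eqref{eqn:Difference} with $z$ therefore yields, for some $c > 0$,
\begin{equation}
\label{eqn:Diff1}
\ddt \big( \eps \norm{z}_{L^{2}}^{2} + \norm{V \zeta}_{L^{2}}^{2} \big) + c \norm{\Grad z}_{L^{2}}^{2} \leq C (W + Y) Y.
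\end{equation}

Next apply $Z^{\alpha}$, $|\alpha| \leq 1$, and pair with $Z^{\alpha} \zeta$, as in Step~4. By \eqref{eqn:Jacobi} for both flows,
\[
A^{T} : Z_{i} \Grad \zeta = (A' - A)^{T} : Z_{i} \Grad X'.
\]
The $\norm{\cdot}_{(1)}$ norm of this is at most $CY$, so the pressure term is at most $C \norm{\pi}_{L^{2}} Y$. The remaining errors from $P(z,\pi)$ are at most $C ( \norm{\Grad z}_{L^{2}} + \norm{\pi}_{L^{2}} + Y ) Y$. Using Theorem~\ref{thm:Commutator} with $k = 1$, we obtain
\begin{equation}
\label{eqn:Diff2}
\ddt \sum_{|\alpha| \leq 1} \Big( \tfrac{1}{2} \norm{(Z^{\alpha} \Grad \zeta) A}_{L^{2}}^{2} + \eps \inner{Z^{\alpha} z}{Z^{\alpha} \zeta} \Big) + \tfrac{1}{4} W^{2} \leq C \norm{\Grad z}_{L^{2}}^{2} + C \lambda Y^{2}.
\end{equation}

Add a large multiple of \eqref{eqn:Diff1} to \eqref{eqn:Diff2}. The terms in $\Grad z$ and $W$ on the right are then absorbed. Since $|\inner{Z^{\alpha} z}{Z^{\alpha} \zeta}| \leq C \norm{z}_{L^{2}} \norm{\Grad \zeta}_{(1)}$, the quantity being differentiated controls $\norm{\Grad \zeta}_{(1)}^{2} + \eps \norm{z}_{L^{2}}^{2}$. It vanishes at $t = 0$ and $\lambda$ is integrable, so Gronwall's inequality completes the proof.
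\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Existence} and~\ref{thm:Sheets}]
Consider any sequence of striated solutions with the same $u_{0}$ that satisfies \eqref{eqn:Uniform}, with $\norm{b^{j}}_{(11)}$ bounded and $b_{i}^{j} b_{l}^{j} \rightharpoonup \mu_{il}$. The functions $Z_{i} X^{j}$ are uniformly Lipschitz in space and time, and so precompact in $C^{0}$. Let $E^{jk}$ be the error in Proposition~\ref{prop:Difference} for the pair $X^{j}, X^{k}$. For smooth $\varphi$,
\[
\inner{E^{jk}}{\varphi} = \sum_{i,l} \int (b_{i}^{k} b_{l}^{k} - b_{i}^{j} b_{l}^{j}) \, Z_{i} X^{k} \cdot Z_{l} \varphi \to 0 \qquad \text{as } j, k \to \infty.
\]
By \eqref{eqn:V2} we also have $|\inner{Z^{\alpha} E^{jk}}{\varphi}| \leq C \norm{\varphi}_{*}$ for $|\alpha| \leq 1$. Thus the frequencies above $N$ contribute $O(N^{-1/2})$ to $\norm{E^{jk}}_{(1,-1)}$. This norm is therefore bounded, and tends to zero for each $t$.

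By Proposition~\ref{prop:Difference}, $v^{j}$ is Cauchy in $L^{2}(0,T_{*}; H^{1})$. In view of the Lipschitz bounds, $X^{j}$ and $Z_{i} X^{j}$ converge uniformly, and $u^{j}$ converges in $L^{2}(0,T_{*}; C^{0})$ to a field $u$ whose flow is $X = \lim X^{j}$. For smooth $\phi$,
\[
\int (B^{j} \otimes B^{j}) : \Grad \phi = \sum_{i,l} \int (Z_{i} X^{j} \otimes Z_{l} X^{j}) : (\Grad \phi)(X^{j}) \, b_{i}^{j} b_{l}^{j},
\]
and this converges to the same expression with $X$ and $\mu_{il}$. So $u$ solves the equation described in Theorem~\ref{thm:Sheets}, and \eqref{eqn:Uniform} passes to the limit by weak-$*$ compactness. Interleaving two sequences shows that the limit depends only on $u_{0}$ and $\mu$.

To prove Theorem~\ref{thm:Existence}, apply this to the smooth solutions whose data $b^{j}$ are mollifications of $b$. (If $u_{0}$ is not smooth, mollify it too, with $j$ fixed, and remove this mollification first. By \eqref{eqn:Hk} and \eqref{eqn:Uniform}, the limit is an $H^{8}$ solution on $[0,T_{*}]$ satisfying \eqref{eqn:Uniform}.) Here $\norm{b^{j}}_{(11)} \leq C(\ZZ) M$ and $\mu_{il} = b_{i} b_{l}$. Define $B$ by $B \circ X = (\Grad X) B_{0}$. Then $B \in C([0,T_{*}]; L^{2})$ is divergence-free and solves \eqref{eqn:MHD-B}, so we have a striated solution.

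Pairing \eqref{eqn:Lagrange} with $v$ gives the energy equality. Uniqueness is Proposition~\ref{prop:Difference} with $E = 0$, and smoothness for smooth data then follows from Proposition~\ref{prop:Uniform}. Finally, the solutions just constructed satisfy \eqref{eqn:Uniform}. The first two paragraphs therefore apply to them, which proves Theorem~\ref{thm:Sheets}.
\end{proof}

The requirement that $B_{0}$ be tangent to the striation cannot be dropped. Take $\eps = 0$, $n = 2$ and $\ZZ = (\pd_{1})$, and let $w(x_{2})$ have zero mean, with $w' \in L^{2} \setminus L^{\infty}$. Then $u = (\ee^{-t} w, 0)$, $B = (-\ee^{-t} w', 1)$ solves \eqref{eqn:MHD}. All the norms $\norm{B_{0}}_{(k)}$ are finite, but $u$ is never Lipschitz.

\section{A geometric regularity criterion}
\label{sec:Direction}

In this section $n = 2$ and $\Div B = 0$.

\begin{repthm}{thm:Direction}
A smooth solution of \eqref{eqn:MHD} on $[0,T)$, $T < \infty$, that satisfies \eqref{eqn:Direction} for some $\Lambda > 0$ extends smoothly beyond time $T$.
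\end{repthm}

Put $e = B/|B|$ and $\kappa(t) = 10 + \sup_{\{|B| > \Lambda\}} |\Grad e|$, so that $\kappa \in L^{2}(0,T)$. Where $|B| > \Lambda$, both $|\Div e|$ and $|(e \cdot \Grad) e|$ are at most $\kappa$, and
\begin{equation}
\label{eqn:Along}
(e \cdot \Grad) \log |B| = -\Div e.
\end{equation}
The corresponding identity for vortex lines was exploited by \cite{DHY05}. Here it prevents the magnetic energy from concentrating on anything smaller than a curve.

\begin{lemma}
\label{lem:Morrey}
If $D$ is a disc of radius $\rho$ and $S = D \cap \{ |B| > 3\Lambda \}$, then
\[
\int_{S} |B|^{2} \leq 12 \kappa \rho \norm{B}_{L^{2}}^{2}.
\]
\end{lemma}

\begin{proof}
Fix the time, and let $\phi_{s}$ be the flow of $e$, with Jacobian $J_{s}$. By \eqref{eqn:Along}, for $x \in S$ and $0 \leq s \leq 1/\kappa$ we have $|B(\phi_{s} x)| \geq |B(x)|/3 > \Lambda$ and $|B(\phi_{s} x)| J_{s}(x) = |B(x)|$. Hence
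\[
\int_{S} |B|^{2} \leq 3 \int_{\phi_{s} S} |B|^{2}.
\]
These trajectories have length at most $1/10$ and turn through at most one radian. If $y \in \phi_{s} S \cap \phi_{s'} S$, the points $\phi_{-s} y$ and $\phi_{-s'} y$ of $D$ are therefore at least $|s - s'|/2$ apart, and so $|s - s'| \leq 4\rho$. Averaging the last display over $s \in [0, 1/\kappa]$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Direction}]
The energy equality bounds $\norm{B}_{L^{2}}$, $\eps \norm{u}_{L^{2}}$ and $\int_{0}^{T} \norm{\Grad u}_{L^{2}}^{2}$. For $T_{0} \leq t < T$ put
\[
\Gamma(t) = \int_{T_{0}}^{t} \norm{\Grad u}_{L^{\infty}}, \qquad \omega = \int_{T_{0}}^{T} \big( \kappa^{2} + \norm{\Grad u}_{L^{2}}^{2} \big).
\]
We can make $\omega \leq 1$ as small as we like by taking $T_{0}$ near $T$. By \eqref{eqn:Hk}, it is enough to bound $\Gamma$. Below, the constants $C$ are independent of $T_{0}$, the constants $K$ may depend on $T_{0}$, and neither depends on $t$.

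Let $\chi$ be a smooth function equal to $0$ on $[0, 3\Lambda]$ and to $1$ on $[4\Lambda, \infty)$, and let $h(s) = s^{2} \chi(s)$. We split the force as
\[
\Div (B \otimes B) = \Div \sigma + F_{1}, \qquad \sigma = (1 - \chi(|B|)) B \otimes B.
\]
By \eqref{eqn:Along},
\[
F_{1} = \Div \big( h(|B|) \, e \otimes e \big) = h(|B|) (e \cdot \Grad) e + \big( h(|B|) - |B| h'(|B|) \big) (\Div e) e.
\]
So $|F_{1}| \leq C \kappa |B|^{2}$, and $F_{1}$ vanishes where $|B| \leq 3\Lambda$. By Lemma~\ref{lem:Morrey}, the integral of $|F_{1}|$ over a disc of radius $\rho$ is at most $C \kappa^{2} \rho$. As $\sigma$ is bounded, the Littlewood--Paley blocks of the force satisfy
\begin{equation}
\label{eqn:Blocks}
\norm{\Delta_{j} \Div (B \otimes B)}_{L^{\infty}} \leq C 2^{j} \kappa^{2}.
\end{equation}

\emph{Step 1: each frequency contributes little.} Let $N_{j} = 2^{j} \int_{T_{0}}^{t} \norm{\Delta_{j} u}_{L^{\infty}}$. We claim that
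\begin{equation}
\label{eqn:Nj}
N_{j} \leq K 2^{-j} + C \omega^{1/3}.
\end{equation}
For $\eps = 0$ this is immediate from \eqref{eqn:Blocks}. For $\eps = 1$ we argue in the spirit of \cite{CheminMasmoudi01}. Duhamel's formula and Bernstein's inequality give
\[
N_{j} \leq C \norm{\Delta_{j} u(T_{0})}_{L^{2}} + C \omega + C \int_{T_{0}}^{t} \norm{\Delta_{j} (u \otimes u)}_{L^{\infty}}.
\]
The part of $u$ at frequencies up to $2^{k}$ is bounded by $C 2^{k/2} \norm{u}_{L^{4}}$, and $\sum_{k} \norm{\Delta_{k} u}_{L^{\infty}}^{2} \leq C \norm{\Grad u}_{L^{2}}^{2}$. The paraproduct decomposition therefore gives
\[
\norm{\Delta_{j} (u \otimes u)}_{L^{\infty}} \leq C \norm{u}_{L^{4}}^{4/3} \sum_{|k - j| \leq 4} \big( 2^{k} \norm{\Delta_{k} u}_{L^{\infty}} \big)^{2/3} + C \norm{\Grad u}_{L^{2}}^{2}.
\]
By Ladyzhenskaya's inequality $\int_{T_{0}}^{T} \norm{u}_{L^{4}}^{4} \leq C \omega$. So H\"older's inequality yields
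\[
N_{j} \leq C \norm{\Delta_{j} u(T_{0})}_{L^{2}} + C \omega + C \omega^{1/3} \sup_{k} N_{k}^{2/3}.
\]
The supremum is finite because $t < T$. It is therefore at most $C$, and \eqref{eqn:Nj} follows.

\emph{Step 2: a H\"older bound.} The usual estimate for $\norm{B}_{C^{1/4}}$ is exponential in $\int \norm{B}_{L^{\infty}}^{2}$, which is too weak for us. We use instead the bounded variable $m = B / (1 + |B|^{2})^{1/2}$. It satisfies
\[
\pd_{t} m + (u \cdot \Grad) m = (\Grad u) m - \big( m \cdot (\Grad u) m \big) m,
\]
and $\sigma$ is a fixed smooth function of $m$, compactly supported in $\{ |m| < 1 \}$. Let $y(t) = \sup_{[T_{0}, t]} \norm{m}_{C^{1/4}}$. Then $\norm{\sigma}_{C^{1/4}} \leq C y$, and the transport equation gives
\begin{equation}
\label{eqn:y}
y(t) \leq K + C \int_{T_{0}}^{t} \big( \norm{\Grad u}_{L^{\infty}} \, y + \norm{\Grad u}_{C^{1/4}} \big).
\end{equation}

We have $\norm{B(t)}_{L^{\infty}} \leq K \ee^{\Gamma(t)}$. If $\eps = 1$, Duhamel's formula gives
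\[
\norm{u(t)}_{L^{4}} \leq K \ee^{2\Gamma(t)} + C \int_{T_{0}}^{t} \norm{\Grad u}_{L^{\infty}} \norm{u}_{L^{4}},
\]
and so $\norm{u(t)}_{L^{4}} \leq K \ee^{C \Gamma(t)}$. For either value of $\eps$, it follows that $F_{2} = F_{1} - \eps (u \cdot \Grad) u$ satisfies
\[
\int_{T_{0}}^{t} \norm{F_{2}}_{L^{4}} \leq K \ee^{C \Gamma(t)}.
\]
Now $u$ solves the linear Stokes system with force $\Div \sigma + F_{2}$. By the Schauder estimate, the first term contributes at most $C y(t)$ to $\norm{\Grad u(t)}_{C^{1/4}}$. For the second we use $W^{2,4} \subset C^{1,1/4}$ if $\eps = 0$. If $\eps = 1$ we use that $\Grad \ee^{s \Laplace} \Leray$ maps $L^{4}$ to $C^{1/4}$ with norm $O(s^{-7/8})$. In both cases
\[
\int_{T_{0}}^{t} \norm{\Grad u}_{C^{1/4}} \leq K \ee^{C \Gamma(t)} + C \int_{T_{0}}^{t} y.
\]
Inserting this in \eqref{eqn:y} and applying Gronwall's inequality, we obtain
\begin{equation}
\label{eqn:Holder}
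y(t) + \int_{T_{0}}^{t} \norm{\Grad u}_{C^{1/4}} \leq K \ee^{C \Gamma(t)}.
\end{equation}

\emph{Step 3: conclusion.} We finish as in \cite{BKM84}. Use \eqref{eqn:Nj} for $j \leq J$ and \eqref{eqn:Holder} for $j > J$, to get
\[
\Gamma(t) \leq K + C \omega^{1/3} J + K 2^{-J/4} \ee^{C \Gamma(t)}.
\]
Let $J$ be the least positive integer with $2^{J/4} \geq \ee^{C \Gamma(t)}$. Then $\Gamma(t) \leq K + C \omega^{1/3} \Gamma(t)$. Choosing $T_{0}$ so that $C \omega^{1/3} \leq 1/2$, we conclude that $\Gamma$ is bounded on $[T_{0}, T)$.
\end{proof}

\section{Conclusion}

Theorems~\ref{thm:Existence} and~\ref{thm:Sheets} show that concentrating a fixed amount of magnetic energy onto smooth flux surfaces cannot drive the lifespan of a solution to zero. Theorem~\ref{thm:Direction} shows that a singularity in 2D would require the field lines to bend or to fan out at arbitrarily small scales, in regions where the field is arbitrarily strong. Whether this can happen for smooth data remains open. Our existence time also depends on a fixed smooth striation, whereas the flow that transports it is in general only Lipschitz. It would be useful to have a version of Theorem~\ref{thm:Existence} that can be restarted from such a rough foliation.

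\appendix
\section{An interpolation inequality}
\label{app:Interpolation}

The following inequality was used in Step~2 of Proposition~\ref{prop:Uniform}.

\begin{lemma}
\label{lem:Interpolation}
For $n \leq 3$ we have $|h|_{(2)} \leq C \big( \norm{h}_{C^{4/5}} + \norm{h}_{(6)} \big)$.
\end{lemma}

\begin{proof}
Let $Z$ be one of the $Z_{i}$, let $0 \leq \gamma' < \gamma < 1$, and put $\vartheta = (\gamma - \gamma')/(\gamma + n/2)$. We show that
\begin{equation}
\label{eqn:OneStep}
\norm{Z h}_{C^{\gamma'}} \leq C \big( \norm{h}_{C^{\gamma}} + \norm{h}_{(k)} \big) \qquad \text{if } k \vartheta > 1.
\end{equation}
The lemma follows by applying this to $h$ with $(\gamma, \gamma', k) = (4/5, 2/5, 6)$, and then to each $Z_{j} h$ with $(\gamma, \gamma', k) = (2/5, 0, 5)$.

Let $\phi_{s}$ be the flow of $Z$. Choose $\varrho \in C_{c}^{\infty}(-1,1)$ with integral one, whose moments of orders $1, \dots, k$ vanish. For $0 < \rho \leq 1$ let
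\[
S_{\rho} h = \int \varrho(s) \, h \circ \phi_{\rho s} \, \rd s, \qquad D_{\rho} = Z (S_{\rho/2} - S_{\rho}) h.
\]
An integration by parts gives $D_{\rho} = \rho^{-1} \int \tilde{\varrho}(s) \, h \circ \phi_{\rho s} \, \rd s$, where $\tilde{\varrho}$ is a fixed test function whose moments of orders $0, \dots, k$ vanish. Hence, using Taylor's formula in $s$ for the second bound,
\[
\norm{D_{\rho}}_{C^{\gamma}} \leq C \rho^{-1} \norm{h}_{C^{\gamma}}, \qquad \norm{D_{\rho}}_{L^{2}} \leq C \rho^{k-1} \norm{h}_{(k)}.
\]
The standard inequality $\norm{g}_{C^{\gamma'}} \leq C \norm{g}_{L^{2}}^{\vartheta} \norm{g}_{C^{\gamma}}^{1 - \vartheta}$ now gives
\[
\norm{D_{\rho}}_{C^{\gamma'}} \leq C \rho^{k \vartheta - 1} \big( \norm{h}_{C^{\gamma}} + \norm{h}_{(k)} \big).
\]
Since $Zh = Z S_{1} h + \sum_{j \geq 0} D_{2^{-j}}$ and $\norm{Z S_{1} h}_{C^{\gamma}} \leq C \norm{h}_{C^{\gamma}}$, this proves \eqref{eqn:OneStep}.
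\end{proof}

\end{document}
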